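\documentclass{amsart}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{slopes}{Slope theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\hyp}[1]{\textup{\textsc{(#1)}}}
\newenvironment{hypothesis}[1]{\smallbreak\noindent\textbf{Hypothesis}~\hyp{#1}\ }{\smallbreak}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\title[Asymptotic behaviour of Mahlerian sequences]{Asymptotic behaviour of Mahlerian sequences and $q$-difference equations}
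\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A sequence is Mahlerian if its generating series satisfies a linear equation with polynomial coefficients between $f(z)$, $f(z^B)$, $f(z^{B^2}),\dots$ This class contains the radix-rational sequences and the solutions of linear divide-and-conquer recurrences. We prove that every complex Mahlerian sequence either has exponential growth, or is bounded by $\exp(o(\log^2n))$, or admits a complete asymptotic expansion of the kind found by de Bruijn for binary partitions. In the last case the growth is governed by a rational number read from the minimal equation, and the leading fluctuation is neither zero nor constant. The proofs rest on an independence theorem for Mahlerian series on the unit circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Linear recurrences which divide the index by a radix $B\geq2$ occur in the analysis of algorithms, in numeration and in the theory of partitions. The binary sum of digits satisfies $s_n=s_{\lfloor n/2\rfloor}+(n\bmod 2)$. The worst-case cost of mergesort satisfies $c_n=c_{\lfloor n/2\rfloor}+c_{\lceil n/2\rceil}+n-1$. The number of partitions of $2n$ into powers of $2$ satisfies $b_n=b_{n-1}+b_{\lfloor n/2\rfloor}$. The first two sequences have polynomial growth and the third does not, yet in each case the generating series solves a Mahler equation
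\begin{equation}\label{eq:mahler}
p_0(z)f(z)+p_1(z)f(z^B)+\dots+p_d(z)f(z^{B^d})=0
\end{equation}
with polynomial coefficients. Sequences with this property are called Mahlerian.

The first two examples are radix-rational, or regular in the sense of \citet{AS}. For this subclass \citet{D08} replaced a collection of special results by one theorem, which expands the running sums in powers of $N$ and $\log N$ with oscillating coefficients. \citet{HK} completed it with a Fourier analysis of these coefficients. As Dumas observes, divide-and-conquer recurrences form a wider frame, and no comparable theorem seems to be known there.

\citet{M40} and \citet{dB} obtained the asymptotics of partitions into powers of $B$. \citet{D93} proposed a classification of Mahlerian sequences by the position of the roots of $p_0$, and \citet{DF} treated a typical case of it, the infinite products of reciprocals of cyclotomic polynomials. These asymptotic formulas concern equations of order one, for which $\log f$ is an explicit sum. For arbitrary order, the behaviour of $f$ along a radius is known for various classes of equations \citep{BCZ,BC,PR}. The strongest general result about the coefficients is the height gap theorem of \citet{ABS}. For an integer sequence it says that the maximal order of $\log|u_n|$ is one of $n$, $\log^2n$, $\log n$, $\log\log n$, $1$, up to unspecified constant factors.

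We determine here the asymptotic behaviour in the range between polynomial and exponential growth, for equations of any order and with any complex coefficients. Poles of $f$ in the unit disc give exponential terms, so assume that there are none. We attach to the minimal equation of $f$ a rational number $\kappa\geq0$. If $\kappa=0$, then $|u_n|\leq\exp(o(\log^2n))$. If $\kappa>0$, put $a=\kappa/\log B$ and define $L=\log n-\log\log n+O(1)$ by $aLe^L=n$. Then
\[
u_n=e^{aL^2/2+\beta L}\,L^{j-1/2}\Bigl(\Phi_{0,r}(L)+\frac{\Phi_{1,r}(L)}{L}+\frac{\Phi_{2,r}(L)}{L^2}+\dotsb\Bigr),
\]
where $r$ is the residue of $n$ modulo a fixed integer and the $\Phi$'s are analytic and pseudo-periodic. At least one $\Phi_{0,r}$ is nonzero, and none is a nonzero constant.

There are two difficulties. An equation of order $d$ has local solutions of several sizes, and without positivity or an explicit formula nothing seems to prevent $f$ from missing the largest one. Moreover the unit circle is in general a natural boundary, so every point of it could contribute to the coefficients.

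Section~\ref{sec:def} defines $\kappa$ and recalls the normal form of the $q$-difference systems which arise near roots of unity. Section~\ref{sec:basic} removes the first difficulty. Theorem~\ref{thm:indep} states that Mahlerian series which are linearly independent over $\C(z)$ remain so over the meromorphic germs at any point of the unit circle. It follows that the largest local solution is always present, and Theorem~\ref{thm:one} describes the behaviour at $z=1$ with no condition on the equation. Section~\ref{sec:expansion} removes the second difficulty, by following the orbits of $z\mapsto z^B$, and proves the main result, Theorem~\ref{thm:main}. Section~\ref{sec:classification} gives the classification of all Mahlerian sequences, Theorem~\ref{thm:class}, and the exact constant for the class $\log^2n$ of the height gap theorem. It also shows that our bounds for $\kappa=0$ are optimal.

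For integer sequences the picture is thus complete. Such a sequence is governed by poles, or by Theorem~\ref{thm:main}, or it is radix-rational and Dumas's theorem applies. For other sequences with $\kappa=0$ we obtain an expansion in the mean when the growth is polynomial, and only upper bounds when it is not.

\section{Mahlerian series and $q$-difference equations}\label{sec:def}

\subsection{Mahlerian series}
The radix $B\geq 2$ is fixed throughout.

\begin{definition}
A series $f(z)=\sum_{n\geq0}u_nz^n$ with complex coefficients, and the sequence $(u_n)$, are \emph{Mahlerian} if \eqref{eq:mahler} holds with polynomials $p_i$ not all zero.
\end{definition}

Mahlerian series form a ring, which contains the radix-rational series \citep{Becker}. They converge near $0$ and extend meromorphically to the open unit disc \citep{D93,BCR}. If some series $g_i(z)$ are linearly independent over $\C(z)$, then so are the $g_i(z^B)$: split a polynomial relation according to the exponents modulo $B$.

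We assume $f\neq0$ and take for \eqref{eq:mahler} the \emph{minimal equation}, in which $d$ is as small as possible and the $p_i$ are coprime. The components of the column vector
\[
Y(z)=\bigl(f(z),f(z^B),\dots,f(z^{B^{d-1}})\bigr)^{\mathrm{tr}}
\]
are then linearly independent over $\C(z)$, and $p_0p_d\neq0$. The companion matrix $A\in\GL_d(\C(z))$ satisfies $Y(z)=A(z)Y(z^B)$, and its poles are roots of $p_0$. We write
\[
A_m(z)=A(z)A(z^B)\dotsm A(z^{B^{m-1}}),\qquad\text{so that}\qquad Y(z)=A_m(z)Y(z^{B^m}).
\]

A point of the unit circle is \emph{periodic} if it is periodic under $z\mapsto z^B$. Periodic points are roots of unity, they are dense in the circle, and the orbit of every root of unity $\xi$ lands on a cycle. By the last formula, the components of all the vectors $Y(\xi z^{B^k})$ lie in the $\C(z)$-span of those of the $Y(\zeta z)$, with $\zeta$ in that cycle. Hence $f(\xi z)$ is Mahlerian, and so is
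\begin{equation}\label{eq:section}
\sum_{n\equiv r\ (\mathrm{mod}\ M)}u_nz^n=\frac1M\sum_{\xi^M=1}\xi^{-r}f(\xi z).
\end{equation}

\subsection{Notations and hypotheses}
For a matrix of meromorphic functions, $\ord_\zeta$ denotes the least order of vanishing of its entries at $\zeta$. It is negative at a pole.

\begin{definition}
The \emph{exponent} of $f$ at a periodic point $\zeta$ is
\[
\kappa(\zeta)=-\lim_{m\to\infty}\frac1m\ord_\zeta A_m,
\]
where $m$ runs through the multiples of the period of $\zeta$. The \emph{exponent} of $f$ is $\kappa=\max(0,\sup_\zeta\kappa(\zeta))$.
\end{definition}

The limit exists by subadditivity, and Lemma~\ref{lem:normal} below shows that it is rational. It does not change if $Y$ is replaced by another basis of the same $\C(z)$-space. Let $\cZ$ be the union of the cycles on the unit circle which contain a root of $p_0$. This set is finite, and $\kappa(\zeta)\leq0$ for $\zeta\notin\cZ$. Therefore $\kappa$ is a nonnegative rational number.

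The main theorem uses the first two of the following hypotheses.
\begin{hypothesis}{hol}
The series $f$ is holomorphic in the open unit disc.
\end{hypothesis}
\begin{hypothesis}{pos}
The exponent $\kappa$ is positive.
\end{hypothesis}
\noindent The other two serve only to refine the bounds when $\kappa=0$.
\begin{hypothesis}{cyc}
Every root of $p_0$ of modulus $1$ is a root of unity.
\end{hypothesis}
\begin{hypothesis}{dio}
Every root $\eta$ of $p_0$ of modulus $1$ is a root of unity, or satisfies $|\eta^n-1|\geq(n+1)^{-c}$ for some $c$ and all $n\geq1$.
\end{hypothesis}
\noindent If the $u_n$ are algebraic, the minimal equation can be taken with algebraic coefficients, and \hyp{dio} holds by \citet[Th.~3.1]{Baker}.

The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Normal form}
Let $\bK=\C(\{t\})$ be the field of meromorphic germs at $t=0$. If $q=B^P$ and $\zeta^q=\zeta$, the vector $y(t)=Y(\zeta e^{-t})$, defined for $\re t>0$, solves the $q$-difference system
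\begin{equation}\label{eq:qdiff}
y(t)=\cA(t)y(qt),\qquad \cA(t)=A_P(\zeta e^{-t}).
\end{equation}
We use the following result, which goes back to \citet{BG}. See \citet{Sauloy} and \citet[Ch.~2--3]{RSZ}; sign conventions vary.

\begin{slopes}
Let $q>1$ and $\cA\in\GL_d(\bK)$. There are an integer $r\geq1$ and $G\in\GL_d(\C(\{t^{1/r}\}))$ such that $G(t)\cA(t)G(qt)^{-1}$ is block upper triangular with diagonal blocks $t^{-\mu_1}\Gamma_1,\dots,t^{-\mu_k}\Gamma_k$. Here the $\Gamma_i$ are constant and invertible, and $\mu_1<\dots<\mu_k$ lie in $\frac1r\Z$. The $\mu_i$ are uniquely determined: they are the slopes of the Newton polygon of the system. If they are integers, one can take $r=1$.
\end{slopes}

\begin{lemma}\label{lem:normal}
Let $\zeta$ be periodic. For all multiples $P$ of some positive integer, $q=B^P$ satisfies $\zeta^q=\zeta$, the number $\mu=P\kappa(\zeta)$ is an integer, and there is $G\in\GL_d(\bK)$ such that
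\begin{equation}\label{eq:normal}
T(t):=G(t)\cA(t)G(qt)^{-1}=t^{-\mu}\begin{pmatrix}N(t)&U(t)\\0&\Gamma\end{pmatrix}.
\end{equation}
Here $N$ and $U$ are holomorphic at $0$, $N(0)=0$, and $\Gamma$ is a constant invertible matrix of size at least $1$. The blocks $N$ and $U$ may be empty.
\end{lemma}

\begin{proof}
Start with $P$ equal to the period. Replacing $P$ by $rP$ replaces $\cA$ by $\cA(t)\cA(qt)\dotsm\cA(q^{r-1}t)$ and $q$ by $q^r$. The triangular form shows that this multiplies the slopes by $r$. So we may assume that they are integers and that $G\in\GL_d(\bK)$. Put $\mu=\mu_k$ and multiply the $i$th block of rows of $G$ by $t^{(k-i)s}$, where $s$ is a large integer. The block $(i,i')$ of $T$ is multiplied by a nonzero constant times $t^{(i'-i)s}$, which gives \eqref{eq:normal}. Finally
\begin{equation}\label{eq:telescope}
A_{mP}(\zeta e^{-t})=G(t)^{-1}\,T(t)T(qt)\dotsm T(q^{m-1}t)\,G(q^mt).
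\end{equation}
The product of the $T$'s has order exactly $-m\mu$, so $\kappa(\zeta)=\mu/P$.
\end{proof}

Thus $\kappa$ is read from finitely many Newton polygons. When $\zeta^B=\zeta$, the polygon is that of \eqref{eq:mahler} itself, and
\begin{equation}\label{eq:newton}
\kappa(\zeta)=\max_{1\leq i\leq d}\frac{\ord_\zeta p_0-\ord_\zeta p_i}{i}.
\end{equation}

\section{Basic independence theorem}\label{sec:basic}

\subsection{Independence on the unit circle}
The last rows of $Gy$ measure the component of $y$ along the largest local solutions. If they vanished, the components of $Y$ would be linearly dependent over the germs at $\zeta$. We show that this never happens. The joint use of the dilation $t\mapsto qt$ and the translation $t\mapsto t+2\pi\ii$ also appears, for another purpose, in \citet{SS}.

\begin{theorem}\label{thm:indep}
Mahlerian series which are linearly independent over $\C(z)$ are linearly independent over the field of meromorphic germs at any point of the unit circle.
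\end{theorem}

\begin{proof}
The given series and their images under the iterates of $z\mapsto z^B$ span a finite-dimensional space over $\C(z)$. Complete the given series to a basis, which in this proof we call $Y$. The components of $Y(z^B)$ form a basis too, so $Y(z)=A(z)Y(z^B)$ for an invertible rational matrix $A$. A relation near a point of the circle is also a relation near some periodic point $\zeta$. We use the notation \eqref{eq:qdiff} at that point.

Let $\mathcal R$ be the $\bK$-space of rows $\rho(t)$ over $\bK$ such that $\rho(t)y(t)=0$ for small $t$ with $\re t>0$. Suppose that its dimension $e$ is positive, and let $R(t)$ be its basis in reduced row echelon form.

\emph{The matrix $R$ is a function of $z$.} By \eqref{eq:qdiff}, the rows of $R(t/q)\cA(t/q)$ are $e$ independent elements of $\mathcal R$. Hence
\[
R(t)=\Delta(t)^{-1}R(t/q)\cA(t/q),
\]
where $\Delta(t)$ is the square submatrix of $R(t/q)\cA(t/q)$ in the pivot columns of $R$. As $\cA$ is meromorphic in $\C$, this formula extends $R$ from any disc about $0$ to a disc $q$ times larger. So $R$ is meromorphic in $\C$, and $Ry=0$ in the whole right half-plane. Since $y$ has period $2\pi\ii$, the matrix $R(t+2\pi\ii)$ is also a reduced echelon basis of $\mathcal R$, and therefore equals $R(t)$. Thus $R(t)=S(\zeta e^{-t})$ with $S$ meromorphic in $\C^*$. We have $SY=0$, and the matrices $S(z)A_P(z)$ and $S(z^q)$ have the same row space.

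\emph{The matrix $S$ is rational.} Form the row of the $e\times e$ minors of $S$. By Weierstrass's theorem we can multiply it by a meromorphic function to obtain a row $v(z)$ which is holomorphic and nowhere zero in $\C^*$. Let $H$ be the $e$th compound matrix of $A_P$, multiplied by a common denominator. It is a polynomial matrix with $\det H\neq0$, and
\begin{equation}\label{eq:plucker}
v(z)H(z)=h(z)\,v(z^q)
\end{equation}
for some meromorphic function $h$. Since $v$ vanishes nowhere, $h$ is holomorphic in $\C^*$ and vanishes only at roots of $\det H$.

For a nonzero holomorphic function or row $g$ in $\C^*$, let $I_g(s)$ be the mean of $\log\norm g$ on the circle $|z|=\exp s$. For a function, Jensen's formula says that $I_g$ is convex and piecewise linear, and that its slope jumps by the number of zeros on the circle. Hence $|I_h(s)|\leq C(1+|s|)$, and \eqref{eq:plucker} gives
\[
I_v(qs)\leq I_v(s)+C(1+|s|)\qquad(s\in\mathbb R).
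\]
Iterating from the interval $[-1,1]$, we obtain $I_v(s)\leq C(1+|s|)$. Every nonzero constant linear combination $g$ of the entries of $v$ satisfies the same upper bound. So $I_g$ has bounded slope, and $g$ has finitely many zeros in $\C^*$.

A nonconstant quotient of two entries of $v$ therefore takes each value, including $\infty$, finitely often. By Picard's theorem it is rational. Up to sign, the entries of the echelon matrix $S$ are such quotients. So $SY=0$ is a nontrivial relation over $\C(z)$, a contradiction.
\end{proof}

For the pair $1,f$ this is the natural boundary theorem of \citet{Rande}; see also \citet{BCR}. Applied to monomials, Theorem~\ref{thm:indep} gives the same statement for algebraic independence.

\subsection{Expansions at periodic points}
For $\re t>0$ we put
\[
w=-\log t,\qquad \theta_a(t)=e^{aw^2/2}\quad(a\in\mathbb R),
\]
so that $w$ lies in the strip $|\im w|<\pi/2$.

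\begin{definition}
A \emph{pseudo-periodic function} is a finite sum of terms $e^{\ii\vartheta w}\varphi(w)$, where $\vartheta$ is real and $\varphi$ is holomorphic in the strip, with a positive integer multiple of $\log B$ as a period. These functions form a ring $\cP$ without zero divisors.
\end{definition}

The ring $\cP$ is stable under differentiation and real translations. Its elements are bounded in closed substrips and almost periodic on the real axis. In particular a nonzero element exceeds some $c>0$ in modulus somewhere in every sufficiently long real interval.

\begin{definition}
A function $g(t)$ has an \emph{$a$-expansion} if there are $\Psi_{\alpha,j}\in\cP$, for $\alpha\in\mathbb R$ and integers $j\geq0$, with the following property. For each $K$, only finitely many $\Psi_{\alpha,j}$ with $\alpha\geq-K$ are nonzero, and
\[
g(t)=\theta_a(t)\Bigl(\sum_{\alpha\geq-K,\ j}e^{\alpha w}w^j\,\Psi_{\alpha,j}(w)+O(|t|^K)\Bigr)
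\]
as $t\to0$ in each sector $|\arg t|\leq\pi/2-\varepsilon$.
\end{definition}

A finite sum of such terms, whose lexicographically largest nonzero index is $(\alpha,j)$, is not $o(e^{\alpha w}w^j)$ on the real axis. So the coefficients are unique. For the same reason, an $a$-expansion exists as soon as for each $K$ some finite sum gives the error $O(|t|^K)$. A function with an $a$-expansion has the zero $a'$-expansion for every $a'>a$, so it has a nonzero expansion for at most one value of $a$. Finally, the existence of an $a$-expansion, and its vanishing, are preserved by sums, by multiplication by elements of $\bK$, and by the substitutions $t\mapsto B^{\pm1}t$.

\begin{proposition}\label{prop:local}
Assume \hyp{hol}. Let $\zeta$ be periodic and $a=\kappa(\zeta)/\log B$. The components of $Y(\zeta e^{-t})$ have $a$-expansions, and these are not all zero.
\end{proposition}

\begin{proof}
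Use Lemma~\ref{lem:normal}. As $a=\mu/\log q$, we have $\theta_a(qt)=q^{\mu/2}t^\mu\theta_a(t)$. For small $t$ the vector $X=\theta_a^{-1}Gy$, cut into two blocks $X'$ and $W$, satisfies
\begin{equation}\label{eq:X}
X'(t)=q^{\mu/2}\bigl(N(t)X'(qt)+U(t)W(qt)\bigr),\qquad W(t)=q^{\mu/2}\Gamma\,W(qt).
\end{equation}
Choose a matrix $\Lambda$ with $e^{\Lambda\log q}=q^{\mu/2}\Gamma$. The second equation says that
\[
W(t)=e^{\Lambda w}\varphi(w),
\]
where $\varphi$ has period $\log q$ and so extends holomorphically to the whole strip.

The matrices in \eqref{eq:X} are bounded near $0$. After $O(\log1/|t|)$ steps we reach a compact part of the sector, so $X(t)=O(|t|^{-c})$ in the sector. Apply the first equation $k$ times and use the second to express every $W(q^it)$ through $W(t)$. This gives
\[
X'(t)=H_k(t)W(t)+q^{k\mu/2}N(t)\dotsm N(q^{k-1}t)X'(q^kt)=H_k(t)W(t)+O(|t|^{k-c}),
\]
with $H_k$ holomorphic at $0$. For each $K$ there is therefore a matrix $H$ of Laurent polynomials such that
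\begin{equation}\label{eq:local}
y(t)=\theta_a(t)\bigl(H(t)e^{\Lambda w}\varphi(w)+O(|t|^K)\bigr).
\end{equation}
The entries of $H(t)e^{\Lambda w}$ are linear combinations of functions $w^je^{(\alpha+\ii\vartheta)w}$. Hence the expansions exist.

Suppose that they all vanish. Then $W(t)=O(t^K)$ for every $K$ as $t\to0^+$. Letting $k\to\infty$ in $W(t)=e^{-k\Lambda\log q}W(q^{-k}t)$, we find $W=0$. So the last row of $G$ annihilates $y$, contrary to Theorem~\ref{thm:indep}.
\end{proof}

\subsection{Persistence of the fluctuations}
At the point $1$ the previous proposition applies to $f$ itself. A second use of Theorem~\ref{thm:indep} shows that the coefficients really oscillate.

\begin{theorem}\label{thm:one}
Assume \hyp{hol} and put $a=\kappa(1)/\log B$, with $\kappa(1)$ given by \eqref{eq:newton}. Then $f(e^{-t})$ has a nonzero $a$-expansion. If $a\neq0$, no nonzero coefficient of this expansion extends to an entire function. In particular none is constant.
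\end{theorem}

\begin{proof}
The components of $Y(e^{-t})$ are the $f(e^{-B^it})$, so the first assertion follows from Proposition~\ref{prop:local}.

Let $G_*$ consist of the rows of $G$ which correspond to $\Gamma$, so that $\varphi=\theta_a^{-1}e^{-\Lambda w}G_*y$. By \eqref{eq:local}, a coefficient $\Psi$ is a combination of the components of $\varphi$ with entire functions of $w$ as coefficients. Suppose that $\Psi$ is entire and nonzero, and fix a small nonzero $t_0$ on the imaginary axis. Dividing by $\Psi$, we obtain
\[
1=b(t)G_*(t)y(t),
\]
where the row $b$ is meromorphic in a full neighbourhood of $t_0$.

By Theorem~\ref{thm:indep} at $e^{-t_0}$, the series $1$ and the components of $Y$ are dependent over $\C(z)$. So $1=\rho(z)Y(z)$ for a rational row $\rho$. By the same theorem, $\rho(e^{-t})=b(t)G_*(t)$ near $t_0$. Analytic continuation in a punctured disc about $0$ gives
\[
\rho(e^{-t})G(t)^{-1}=\bigl(0,\ b(t)\bigr),
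\]
where $b$ is now a nonzero row over $\bK$. On the other hand $\rho(z)A_P(z)=\rho(z^q)$, because both rows send $Y(z^q)$ to $1$. With \eqref{eq:normal} this becomes $t^{-\mu}b(t)\Gamma=b(qt)$. Comparing orders at $0$, we get $\mu=0$, that is $a=0$.
\end{proof}

\section{Asymptotic expansion}\label{sec:expansion}

We assume \hyp{hol} in this section. We fix $P$ such that Lemma~\ref{lem:normal} holds at every point of $\cZ$, and from now on
\[
q=B^P,\qquad \mu=P\kappa\in\Z_{\geq0},\qquad a=\frac{\kappa}{\log B}=\frac{\mu}{\log q}.
\]
The periodic poles of $A_P$ on the unit circle lie in $\cZ$. Let $E$ be the finite set of its nonperiodic poles on that circle.

\subsection{Stays near periodic points}
Choose $\delta\in(0,1/q)$ so small that the following conditions hold.
\begin{itemize}
\item[--] The matrix $A_P$ has no pole with $e^{-\delta}\leq|z|<1$.
\item[--] The sets $\{\zeta e^{-t}:|t|\leq q\delta\}$, for $\zeta\in\cZ$, are disjoint.
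\item[--] At each $\zeta\in\cZ$, the matrices $G^{\pm1}$ are holomorphic for $0<|t|\leq q\delta$, and $\norm{T(t)}\leq C|t|^{-\mu}$ for $0<|t|\leq\delta$.
\end{itemize}
The last bound is available because $\kappa(\zeta)\leq\kappa$. Put $D_\zeta=\{\zeta e^{-t}:|t|\leq\delta\}$.

Let $|z|=e^{-x}$ with $0<x\leq\delta$, and put $L=\log(1/x)$ and $z_k=z^{q^k}$. Let $\nu$ be the least integer with $q^\nu x>\delta$. Then $\nu\log q=L+O(1)$ and
\[
Y(z)=A_P(z_0)A_P(z_1)\dotsm A_P(z_{\nu-1})\,Y(z_\nu),\qquad \norm{Y(z_\nu)}\leq C.
\]
A \emph{stay} is a maximal run of consecutive indices $k$ for which $z_k$ lies in the same $D_\zeta$. All these indices are less than $\nu$. The other indices less than $\nu$ are \emph{free}. For $\eta\in E$, the \emph{depth} of $k$ is
\[
d_\eta(k)=\max\bigl(0,-\log_q|z_k-\eta|\bigr).
\]
Since $|z_k-\eta|\geq1-e^{-x}$, we always have $d_\eta(k)\leq C\nu$. All constants below are independent of $z$.

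\begin{lemma}\label{lem:stays}
Let $\ell$ be the length of a longest stay, with $\ell=0$ if there is none. Then
\[
\log_q\norm{Y(z)}\leq\frac{\mu\ell\nu}{2}+C\nu+C\sum_{\eta\in E}\ \sum_{k\text{ free}}d_\eta(k).
\]
\end{lemma}

\begin{proof}
Consider a stay of length $s$ which begins at $\zeta e^{-t}$, with $|t|\leq\delta$. Its points are the $\zeta e^{-q^it}$ for $0\leq i<s$, and $\delta<q^s|t|\leq q\delta$. By \eqref{eq:telescope}, the product of the matrices along the stay has norm at most
\[
C|t|^{-c}\prod_{i=0}^{s-1}C(\delta q^{i-s})^{-\mu}\leq q^{\mu s^2/2+Cs}.
\]
The lengths of the stays satisfy $\sum s\leq\nu$ and $\sum s^2\leq\ell\nu$. At a free index, the only poles of $A_P$ which $z_k$ can approach are those of $E$. Hence $\log_q\norm{A_P(z_k)}\leq C+C\sum_\eta d_\eta(k)$.
\end{proof}

\subsection{Noise}
One passage near a point of $E$ can contribute as much as one step of a stay. However an orbit cannot return quickly to a nonperiodic point.

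\begin{lemma}\label{lem:noise}
Let $\eta\in E$. For every integer $R\geq1$ there is $C_R$ such that every interval $I$ of $m$ indices less than $\nu$ satisfies
\begin{equation}\label{eq:noise}
\sum_{k\in I}d_\eta(k)\leq C_Rm+C\nu\Bigl(1+\frac mR\Bigr),
\end{equation}
with $C$ independent of $R$. Moreover $\sum_{k<\nu}d_\eta(k)$ is $O(\nu)$ under \hyp{cyc} and $O(\nu\log 2\nu)$ under \hyp{dio}.
\end{lemma}

\begin{proof}
The map $z\mapsto z^{q^i}$ is $q^i$-Lipschitz on the closed unit disc. So for $i\geq1$
\begin{equation}\label{eq:return}
0<|\eta^{q^i}-\eta|\leq q^i|z_k-\eta|+|z_{k+i}-\eta|.
\end{equation}
If $C_R$ is large enough, two indices of depth greater than $C_R$ are therefore at least $R$ apart. There are at most $1+m/R$ of them in $I$, and \eqref{eq:noise} follows.

Some power $\eta^{B^i}$ with $0\leq i<P$ is a root of $p_0$. Hence $\eta$ inherits the property stated in \hyp{cyc} or \hyp{dio}.

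Suppose that $\eta$ is a root of unity. Then $|\eta^{q^i}-\eta|\geq2c$ for all $i\geq 1$, with $0<c<1$. Call $k$ deep if $|z_k-\eta|<c$. If $k$ and $k+i$ are consecutive deep indices, \eqref{eq:return} gives $d_\eta(k)\leq i+C$. The last deep index has depth $O(\nu)$, and the indices which are not deep have bounded depth. The sum is thus $O(\nu)$.

Otherwise \hyp{dio} gives $|\eta^{q^i}-\eta|\geq q^{-ci}$. By \eqref{eq:return}, two indices of depth at least $D\geq1$ are at least $D/(c+2)$ apart. There are at most $1+C\nu/D$ such indices, and we sum over the integers $D\leq C\nu$.
\end{proof}

When $\kappa>0$, each step spent outside the longest stay costs a fixed power of $x$, and the noise cannot repay it.

\begin{proposition}\label{prop:arcs}
Assume \hyp{hol} and \hyp{pos}. For every $K>0$ there are a finite set $\Xi$ of roots of unity and a number $V>0$ such that, for all small $x$,
\[
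\norm{Y(z)}\leq e^{aL^2/2-KL}
\]
on the circle $|z|=e^{-x}$, outside the arcs $\{\xi e^{-x(1+\ii v)}:|v|\leq V\}$, $\xi\in\Xi$.
\end{proposition}

\begin{proof}
Put $m=\nu-\ell$. The free indices lie in at most two intervals of total length $m$. Insert \eqref{eq:noise} in Lemma~\ref{lem:stays}, with $R$ large and fixed. Since $\mu\geq1$,
\[
\log_q\norm{Y(z)}\leq\frac{\mu(\nu-m)\nu}{2}+\frac{m\nu}{4}+C\nu\leq\frac{\mu\nu^2}{2}-\frac{m\nu}{4}+C\nu .
\]
For small $x$ this gives $\log\norm{Y(z)}\leq aL^2/2+(C-m/8)L$. The required bound holds unless $m\leq m_0:=\lceil8(C+K)\rceil$.

Let $m\leq m_0<\nu$. The longest stay begins at an index $k\leq m_0$, with $z_k=\zeta e^{-t}$ and $q^{\ell-1}|t|\leq\delta<q^\nu x$. Thus $|t|\leq q^{m_0+1}x$. We have $z=\xi e^{-t/q^k}$ with $\xi^{q^k}=\zeta$, and $\re(t/q^k)=x$. So we can take $\Xi=\{\xi:\xi^{q^{m_0}}\in\cZ\}$ and $V=q^{m_0+1}$.
\end{proof}

The remaining arcs lie in fixed sectors, where the expansions of Section~\ref{sec:basic} are uniform.

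\subsection{General case}
We can now extract the coefficients.

\begin{theorem}\label{thm:main}
Let $(u_n)$ be a complex Mahlerian sequence which satisfies \hyp{hol} and \hyp{pos}. Put $a=\kappa/\log B$ and let $L=L_n>0$ be the solution of $aLe^L=n$. There are a real number $\beta$, integers $j\geq0$ and $M\geq1$, and pseudo-periodic functions $\Phi_{k,r}$, for $k\geq0$ and $r\in\Z/M\Z$, such that for every $k_0\geq1$
\begin{equation}\label{eq:main}
u_n=e^{aL^2/2+\beta L}\,L^{j-1/2}\Bigl(\sum_{k<k_0}\frac{\Phi_{k,r}(L)}{L^k}+O\bigl(L^{-k_0}\bigr)\Bigr)
\end{equation}
as $n\to\infty$ with $n\equiv r\pmod M$. At least one of the functions $\Phi_{0,r}$ is nonzero. Those which are nonzero are not constant, and do not even extend to entire functions.
\end{theorem}

\begin{proof}
\emph{The dominant points.} Let $\xi$ be a root of unity and choose $m$ such that $\zeta=\xi^{B^m}$ is periodic. We have $Y(\xi e^{-t})=A_m(\xi e^{-t})Y(\zeta e^{-B^mt})$ and $\kappa(\zeta)\leq\kappa$. By Proposition~\ref{prop:local}, $f(\xi e^{-t})$ has an $a$-expansion. Denote its coefficients by $\Psi_{\xi,\alpha,j}$.

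They are not all zero. Indeed, take $\zeta$ with $\kappa(\zeta)=\kappa$. By the same proposition, one of the components $f(\zeta^{B^i}e^{-B^it})$ of $Y(\zeta e^{-t})$ has a nonzero $a$-expansion.

For a given $K$, Proposition~\ref{prop:arcs} applies along the radius to any $\xi\notin\Xi$. It shows that $\Psi_{\xi,\alpha,j}=0$ for these $\xi$ and $\alpha>-K$. So only finitely many nonzero coefficients have $\alpha>-K$, all roots of unity taken together. Hence there is a lexicographically largest pair $(\alpha,j)$ for which some $\Psi_{\xi,\alpha,j}$ is nonzero. We fix this pair, take $K=|\alpha|+2$ in Proposition~\ref{prop:arcs}, and let $M$ be a common multiple of the orders of the points of $\Xi$. Put $\beta=a+\alpha-1$.

\emph{The saddle point.} Apply Cauchy's formula on the circle $|z|=e^{-x}$ with $x=e^{-L}$, so that $nx=aL$. For large $n$ the arcs are disjoint. Their complement contributes $O(e^{aL^2/2+(a-K)L})$, which is negligible because $a-K\leq\beta-1$. The arc at $\xi$ contributes
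\[
\frac{\xi^{-n}x}{2\pi}\int_{-V}^{V}f(\xi e^{-t})\,e^{nt}\,dv,\qquad t=x(1+\ii v).
\]
With $\lambda=\log(1+\ii v)$ we have $w=L-\lambda$ and
\[
\theta_a(t)e^{nt}=e^{aL^2/2+aL}\,e^{-aL(\lambda-\ii v)}\,e^{a\lambda^2/2}.
\]
Here $\re(\lambda-\ii v)=\frac12\log(1+v^2)\geq0$ and $\lambda-\ii v=v^2/2+O(v^3)$. Therefore the terms of the local expansion with exponent less than $\alpha$, together with the remainder, contribute $O(e^{aL^2/2+(\beta-c)L})$. A term $e^{\alpha w}w^{i}\Psi(w)$ with $i\leq j$ contributes
\[
\frac{\xi^{-n}}{2\pi}\,e^{aL^2/2+\beta L}L^{i}\int_{-V}^Ve^{-aL(\lambda-\ii v)}\,e^{a\lambda^2/2-\alpha\lambda}\Bigl(1-\frac\lambda L\Bigr)^{i}\Psi(L-\lambda)\,dv.
\]
The part $|v|\geq L^{-2/5}$ of this integral is $O(\exp(-cL^{1/5}))$. In the other part put $v=s/\sqrt L$ and expand in powers of $L^{-1/2}$ against the weight $e^{-as^2/2}$. The remainders are uniform because $\Psi$ and its derivatives are bounded in closed substrips. Odd powers of $L^{-1/2}$ carry odd polynomials in $s$ and disappear. The integral is thus
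\[
\sqrt{\frac{2\pi}{aL}}\Bigl(\Psi(L)+\sum_{1\leq k<k_0}\frac{\Psi_k(L)}{L^k}+O(L^{-k_0})\Bigr),
\]
where each $\Psi_k$ is a linear combination of $\Psi$ and its derivatives. Summing over $\xi$ and $i$, we obtain \eqref{eq:main} with
\begin{equation}\label{eq:leading}
\Phi_{0,r}=\frac1{\sqrt{2\pi a}}\sum_{\xi^M=1}\xi^{-r}\,\Psi_{\xi,\alpha,j}.
\end{equation}

\emph{The leading functions.} By Fourier inversion on $\Z/M\Z$, the $\Phi_{0,r}$ are not all zero. Let $\Phi_{0,r}\neq0$ and let $g$ be the Mahlerian series \eqref{eq:section}. By \eqref{eq:leading}, $g(e^{-t})$ has an $a$-expansion whose coefficient of index $(\alpha,j)$ is a nonzero multiple of $\Phi_{0,r}$. A function has a nonzero expansion for only one value of $a$, so this is the expansion which Theorem~\ref{thm:one} attaches to $g$. As $a>0$, the function $\Phi_{0,r}$ is not entire.
\end{proof}

If $\Phi_{0,r}=0$ for some $r$, that residue class can be studied separately, since \eqref{eq:section} is Mahlerian.

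\begin{corollary}\label{cor:max}
Under \hyp{hol} and \hyp{pos},
\[
\log\max_{n\leq N}|u_n|=\frac{\kappa}{2\log B}\log^2\frac{N}{\log N}+O(\log N).
\]
\end{corollary}

\begin{proof}
We have $L_N=\log(N/\log N)+O(1)$, which gives the upper bound. A nonzero $\Phi_{0,r}$ is almost periodic and uniformly continuous, and $L_{n+M}-L_n\to0$. So for large $N$ there is $n\leq N$ in the class $r$ with $L_n=L_N+O(1)$ and $|\Phi_{0,r}(L_n)|\geq c$.
\end{proof}

\begin{example}[Partitions into powers of the radix]
For $(1-z)f(z)=f(z^B)$ with $f(0)=1$, we have $\cZ=\{1\}$ and $\kappa=1$. The equation shows that every root of unity other than $1$ loses at least a factor $t$, so we can take $M=1$. As $\Gamma$ has size $1$, we have $j=0$. Substituting the leading term in the equation gives $\Psi(w)=B^{1/2-\alpha}\Psi(w-\log B)$. Hence $\alpha=1/2$ and
\[
u_n=\exp\Bigl(\frac{L^2}{2\log B}+\Bigl(\frac1{\log B}-\frac12\Bigr)L\Bigr)L^{-1/2}\bigl(\Phi(L)+O(1/L)\bigr),
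\]
where $\Phi$ has period $\log B$. This is the formula of \citet{dB}. The product $\prod_k(1+z^{2^k}+z^{2^{k+1}})^{-1}$ of \citet{DF} also has $\kappa=1$, and there $\cZ$ is the cycle of the primitive cube roots of unity.

Every positive rational number is an exponent. The product $\prod_k(1-z^{B^{pk}})^{-s}$ has exponent $s$ for the radix $B^p$. By Corollary~\ref{cor:max} and Theorem~\ref{thm:class} below, it has exponent $s/p$ for the radix $B$.
\end{example}

\begin{example}[A change of sign]
Let $u_0=0$, $u_1=1$ and $u_n=u_{n-1}-u_{\lfloor n/2\rfloor}$ for $n\geq2$. The sequence begins $0,1,0,-1,-1,-1,0,1,2,3,4,5,5,5,4$, and
\[
(1-z)f(z)+(1+z)f(z^2)=z.
\]
With $2$ in place of $z$ on the right, the solution would be $f=1$. So the left member alone does not determine the growth.

Here $f$ is not rational. If it were, the left member would be bounded at infinity or would have degree at least $3$. Hence $(f,1)$ is a basis of the space spanned by $Y$, and the matrix of the system in this basis is
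\[
\begin{pmatrix}-(1+z)/(1-z)&z/(1-z)\\0&1\end{pmatrix}.
\]
So \hyp{hol} holds, the slopes at $1$ are $0$ and $1$, and $\kappa=1$. As before $M=1$ and $j=0$. The leading term satisfies $\Psi(w)=-2^{3/2-\alpha}\Psi(w-\log2)$, whence
\[
u_n=\exp\Bigl(\frac{L^2}{2\log 2}+\Bigl(\frac1{\log 2}+\frac12\Bigr)L\Bigr)L^{-1/2}\bigl(\Phi(L)+O(1/L)\bigr),
\]
with $\Phi(L+\log2)=-\Phi(L)$ and $\Phi\neq0$.
\end{example}

\section{Mahlerian sequences and radix-rational sequences}\label{sec:classification}

\subsection{Classification}
It remains to collect the cases. We write $\log^+x=\log\max(1,x)$.

\begin{theorem}\label{thm:class}
A nonzero complex Mahlerian sequence is in exactly one of the following cases.
\begin{enumerate}
\item The series $f$ has a pole in the open unit disc. For each $\rho\in(0,1)$,
\[
u_n=\sum_{|\sigma|\leq\rho}\pi_\sigma(n)\sigma^{-n}+O(\rho^{-n}),
\]
where $\sigma$ runs through the poles and the $\pi_\sigma$ are nonzero polynomials.
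\item Hypothesis \hyp{hol} holds and $\kappa>0$. The sequence has the expansion \eqref{eq:main}.
\item Hypothesis \hyp{hol} holds and $\kappa=0$. Then $\log^+|u_n|=o(\log^2n)$. This bound improves to $O(\log n\log\log n)$ under \hyp{dio} and to $O(\log n)$ under \hyp{cyc}.
\end{enumerate}
\end{theorem}

\begin{proof}
The first case is the residue theorem, and the second is Theorem~\ref{thm:main}. In the third, Lemmas~\ref{lem:stays} and~\ref{lem:noise} with $\mu=0$ give $\log\norm{Y(z)}\leq C_R\nu+C\nu^2/R$ for every $R$. They give $C\nu\log2\nu$ under \hyp{dio} and $C\nu$ under \hyp{cyc}. Apply Cauchy's inequality with $x=1/n$, for which $\nu=O(\log n)$.
\end{proof}

In particular, under \hyp{hol},
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\frac{\log^+|u_n|}{\log^2n}=\frac{\kappa}{2\log B}.
\end{equation}

\subsection{Running sums}
The third case contains the radix-rational sequences, whose terms may be erratic. For those, \citet{D08} expands the running sums. An expansion of the same shape holds for all Mahlerian sequences of polynomial growth, by an elementary argument. The polynomial which appears in it is the characteristic polynomial used by \citet{BC}.

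\begin{proposition}\label{prop:mean}
Let $(u_n)$ be Mahlerian with $u_n=O(n^\gamma)$, $\gamma\geq0$. Then
\[
\sum_{n\leq N}u_n=\sum_{\lambda}\sum_{0\leq j<d}N^{\log_B\lambda}(\log N)^j\,\varphi_{\lambda,j}(\log_BN)+O(N^\gamma\log^dN).
\]
Here $\lambda$ runs through the roots of $\sum_ip_i(1)\lambda^{d-i}$ with $|\lambda|>B^\gamma$, and the $\varphi_{\lambda,j}$ are $1$-periodic and H\"older.
\end{proposition}

\begin{proof}
Put $S(x)=\sum_{n\leq x}u_n$, so that $S(x+O(1))=S(x)+O(x^\gamma)$. Summing the coefficients of \eqref{eq:mahler} up to $x$ gives
\[
\sum_ip_i(1)S(x/B^i)=O(x^\gamma).
\]
As the $p_i$ are coprime, there is a least $i_0$ with $p_{i_0}(1)\neq0$. If $i_0=d$ we are done. Otherwise the vector $X(x)=(S(x/B^i))_{0\leq i<d-i_0}$ satisfies $X(Bx)=QX(x)+O(x^\gamma)$ for $x\geq1$, where $Q$ is a companion matrix of the polynomial in the statement.

Let $\Pi$ be the spectral projector of $Q$ for the eigenvalues of modulus greater than $B^\gamma$. Iteration gives $(1-\Pi)X(x)=O(x^\gamma\log^dx)$. On the image of $\Pi$ we have $\norm{Q^{-k}}=O(B^{-(\gamma+c)k})$. So $\Omega(x)=\lim_kQ^{-k}\Pi X(B^kx)$ exists and satisfies
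\[
\Omega(Bx)=Q\,\Omega(x),\qquad \Omega(x)=\Pi X(x)+O(x^\gamma).
\]
If $x,x'\in[1,B^2]$ and $|x-x'|\leq B^{-k}$, then
\[
\Omega(x)-\Omega(x')=Q^{-k}\bigl(\Omega(B^kx)-\Omega(B^kx')\bigr)=O(B^{-ck}).
\]
Thus $\Omega$ is locally H\"older. Write $Q=B^\Lambda$ on the image of $\Pi$. Then $x^{-\Lambda}\Omega(x)$ is a $1$-periodic function of $\log_Bx$, and the result follows.
\end{proof}

\subsection{Integer and algebraic sequences}
Let $h$ be the logarithmic Weil height. We use the following facts from \citet{ABS} about a Mahlerian sequence of algebraic numbers.
\begin{itemize}
\item[--] Its terms lie in a number field.
\item[--] If $h(u_n)=o(\log^2n)$, the sequence is radix-rational (their Theorems~1.1 and~1.2).
\item[--] If $h(u_n)=o(n)$, the nonzero roots of its Mahler denominator are roots of unity. In other words $f$ satisfies an equation, not necessarily minimal,
\begin{equation}\label{eq:denominator}
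z^s\prod_\omega(1-\omega z)\,f(z)=\sum_{i\geq1}r_i(z)f(z^{B^i}),
\end{equation}
with finitely many roots of unity $\omega$ and polynomials $r_i$ over $\overline{\mathbb Q}$.
\end{itemize}
The second fact and Theorem~\ref{thm:class} give the description announced in the introduction.

\begin{corollary}
A Mahlerian sequence of integers has a generating series with a pole in the open unit disc, or admits the expansion \eqref{eq:main}, or is radix-rational.
\end{corollary}

We also obtain the constant in the height gap theorem.

\begin{corollary}
If a nonzero Mahlerian sequence of algebraic numbers satisfies $h(u_n)=o(n)$, then
\[
\limsup_{n\to\infty}\frac{h(u_n)}{\log^2n}=\frac{\kappa}{2\log B}.
\]
\end{corollary}

\begin{proof}
Work in a number field which contains all the data. For a finite place $v$ put $m_v(N)=\max(1,\max_{n\leq N}|u_n|_v)$. The inverse of the product in \eqref{eq:denominator} has integral coefficients. Hence $m_v(N)\leq c_vm_v((N+s)/B)$, with $c_v=1$ for almost all $v$. So the finite places contribute $O(\log n)$ to $h(u_n)$.

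The other places contribute the average of $\log^+|\tau(u_n)|$ over the complex embeddings $\tau$. Each sequence $(\tau(u_n))$ satisfies \hyp{hol}. All have the same exponent, since its definition is algebraic. Formula~\eqref{eq:limsup} gives the upper bound and settles the case $\kappa=0$.

Let $\kappa>0$. We construct a residue class on which, for every $\tau$,
\begin{equation}\label{eq:conjugates}
|\tau(u_n)|=e^{aL^2/2+O(L)}\,|\Phi_\tau(L)+o(1)|,\qquad 0\neq\Phi_\tau\in\cP.
\end{equation}
Theorem~\ref{thm:main} provides such a class for a first embedding. Suppose that we have one for some of the embeddings, and replace $u_n$ by $0$ outside it. By \eqref{eq:limsup} for the first embedding, the new Mahlerian sequence still has exponent $\kappa$, and so do its conjugates. Theorem~\ref{thm:main} applied to the next conjugate gives a subclass on which \eqref{eq:conjugates} holds for it too.

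Finally $\prod_\tau\Phi_\tau$ is a nonzero element of $\cP$, and its factors are bounded on the real axis. As in Corollary~\ref{cor:max}, the $|\Phi_\tau(L_n)|$ are simultaneously bounded below for infinitely many $n$ in the class.
\end{proof}

\subsection{Roots of unity versus other poles}
Theorem~\ref{thm:main} needs no arithmetic condition on the poles of the system. When $\kappa=0$ their arithmetic nature does matter, and the gap which holds for integer sequences disappears.

\begin{example}[A moving pole]
For $|\eta|=1$ let
\[
f_\eta(z)=\sum_{n\geq0}u_n(\eta)z^n=\prod_{k\geq0}\frac{1}{1-z^{B^k}/\eta}.
\]
The minimal equation is $(1-z/\eta)f_\eta(z)=f_\eta(z^B)$. So $\kappa=1/p$ if $\eta$ is periodic with period $p$, and $\kappa=0$ otherwise.

Let $\varepsilon_n$ be any positive sequence tending to $0$. The points $\eta$ for which $|u_n(\eta)|>\exp(\varepsilon_n\log^2n)$ infinitely often form a $G_\delta$ set. By \eqref{eq:limsup} this set contains the periodic points, so it is dense. By Baire's theorem it contains points which are not roots of unity. The bound $o(\log^2n)$ of Theorem~\ref{thm:class} is therefore optimal.

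Now take $B=2$ and $\eta=e^{2\pi\ii\vartheta}$, where the binary expansion of $\vartheta$ is the Thue--Morse word. This number is irrational and not a Liouville number \citep{AC}, so \hyp{dio} holds. Let $D_k$ be the length of the longest common prefix of the word and its $k$th shift. At $z=\eta\exp(-2^{-\nu})$ we have $|1-z^{2^k}/\eta|\leq 2\pi\,2^{-D_k}+2^{k-\nu}$. Every factor of $f_\eta$ has modulus at least $1/2$, and the product over $k\geq\nu$ is bounded below. Thus
\[
\log_2|f_\eta(z)|\geq\sum_{k<\nu/2}\min(D_k,\nu/2)-C\nu.
\]
The prefix of length $2^m$ occurs in each aligned block of length $2^{m+1}$, so $D_k\geq2^m$ for at least $\lfloor\nu/2^{m+2}\rfloor$ indices $k<\nu/2$. The sum is therefore at least $c\nu\log\nu$ for large $\nu$. It follows that $\log^+|u_n(\eta)|$ is not $o(\log n\log\log n)$, and the bound under \hyp{dio} is optimal too.
\end{example}

We do not know whether a sequence of algebraic numbers in the third case of Theorem~\ref{thm:class} always has polynomial growth. By the example, a positive answer would imply that $e^{2\pi\ii\vartheta}$ is transcendental for the Thue--Morse number $\vartheta$.

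\end{document}
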